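\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\T}{\mathsf T}
\newcommand{\mb}{\mathbf}
\newcommand{\Mat}[1]{\begin{bmatrix}#1\end{bmatrix}}
\newtheorem{example}[theorem]{Example}

\title{Solving one linear system is as hard as matrix multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the number of operations needed for the exact solution of a
linear system with $N$ unknowns and one right-hand side. It has been known
since 1969 that $N^{\omega+o(1)}$ operations suffice, where $\omega$ is the
exponent of matrix multiplication. Whether a smaller exponent is possible is
a classical question of algebraic complexity theory. We show that it is not:
at least $\lfloor N/2\rfloor^\omega/12$ operations are necessary. This holds
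even if linear operations and comparisons are free, if roots, exponentials
and logarithms have unit cost, and if the method has to work only on some set
of inputs of positive measure.

The proof follows an arbitrary method towards a nested family of singular
matrices. There the quantities that signal its breakdowns reveal all pivots
of a deflated matrix, and these pivots encode a matrix product. The same
theorem gives the optimal exponents for positive definite systems, least
squares problems, band matrices and five-point discretizations.
\end{abstract}

\section{Introduction}

Let $\omega$ be the infimum of all $\beta$ such that two $N\times N$ matrices
can be multiplied with $O(N^\beta)$ arithmetic operations. By the work of
Strassen~\cite{Str69} and of Bunch and Hopcroft~\cite{BunH74}, a linear system
\begin{equation}\label{Axb}
  \mb A\mb x=\mb b
\end{equation}
with a nonsingular $\mb A\in\RR^{N\times N}$ can be solved with
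$O(N^{\omega+\epsilon})$ operations for every $\epsilon>0$. These methods
factor or invert $\mb A$, and so they deliver much more than the $N$ numbers
that were asked for. Here we study whether a method that computes only $\mb x$
can have a smaller exponent.

We begin with a short account of what is known; a systematic treatment is
given by B\"urgisser, Clausen and Shokrollahi~\cite[Chapter~16]{BurCS97}.
Inversion has exponent $\omega$, because a product can be read off from the
inverse of a block triangular matrix. Baur and Strassen~\cite{BauS83} obtained
the same exponent for the determinant, whose gradient contains the inverse.
B\"urgisser, Karpinski and Lickteig~\cite{BurKL91} added further problems,
among them the computation of a basis of the kernel. The system~\eqref{Axb}
was left open. Differentiation does not help in this case, since the gradient
of a component of $\mb x$ with respect to $\mb A$ has rank one.

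Lower bounds for~\eqref{Axb} have been proved for restricted classes of
methods. Hoffman, Martin and Rose~\cite{HofMR73} showed that on a square grid
no elimination order improves on nested dissection~\cite{Geo73} by more than
a constant factor. Braverman, Hazan, Simchowitz and Woodworth~\cite{BraHSW20}
and, recently, Derezi\'nski, Epperly and Meyer~\cite{DerEM26} treated methods
that access $\mb A$ through matrix-vector products. Bafna and
Vyas~\cite{BafV21} proved that even crude approximate solutions are hard to
find, under a conjecture on the cost of computing the rank. A question of
Vempala on the cost of solving a random system is recorded in~\cite{Ams26}.

The work closest to ours comes from polynomial identity testing. Andrews and
Forbes~\cite{AndF22} showed that every nonzero polynomial in a determinantal
ideal degenerates to a product of leading principal minors.
Andrews~\cite{And22} deduced that such a polynomial is as hard as a matrix
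product of comparable size. We borrow the idea of this degeneration. We also
point out that the simplest case of our result can be derived
from~\cite{And22}. If a method for general $\mb A$ uses only
$+,-,\times,/$, and all four operations are counted, one can carry numerators
and denominators separately, and the last denominator is a multiple of
$\det\mb A$. We have not seen this remark in the literature. It does not apply
when additions are free, or when square roots occur, as they do in the
Cholesky, Householder and Givens methods. The theorem in~\cite{And22} also
concerns a single square product, whereas least squares problems and band
matrices call for rectangular products and direct sums. Our proof does not
rely on that theorem, and it covers all these cases.

Deflation and breakdowns also appear in the framework of Gaul, Gutknecht, Liesen and
Nabben~\cite{GauGLN13}. They showed that a Krylov subspace method with an
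augmented search space is equivalent to one that works with a singular,
{\it deflated} matrix and corrects its result at the end. They used this
hidden deflated matrix to locate the breakdowns of the method. We go in the
opposite direction and recover a deflated matrix from the breakdowns of an
arbitrary exact method.

Section~\ref{sec:frame} sets up the model, and Section~\ref{sec:main} contains
the general lower bound. It is applied to dense matrices
(Section~\ref{sec:dense}), rectangular matrices (Section~\ref{sec:rect}) and
sparse matrices (Section~\ref{sec:sparse}). The results concern exact
solutions, and approximate solutions whose cost is bounded independently of
the input. They do not cover methods whose cost grows with the condition
number or with the required accuracy.

\section{A framework for exact methods and their breakdowns}
\label{sec:frame}

Let $\mb U$ be a real matrix such that $\mb U^\T\mb A\mb U$ is nonsingular,
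and put
\[
  \mb M=\mb U(\mb U^\T\mb A\mb U)^{-1}\mb U^\T,\qquad
  \mb P=\mb I-\mb A\mb M,\qquad \mb Q=\mb I-\mb M\mb A .
\]
Then $\widehat{\mb x}$ solves the deflated system
$\mb P\mb A\widehat{\mb x}=\mb P\mb b$ if and only if
$\mb Q\widehat{\mb x}+\mb M\mb b$ solves~\eqref{Axb};
cf.~\cite[Section~3]{GauGLN13}. We need two instances in which $\mb U$
consists of coordinate vectors, so that the nonzero block of $\mb P\mb A$ is a
Schur complement. The first is
\begin{equation}\label{C}
  \mb C=\Mat{\mb I&\mb Z\\ \mb Y&\mb X},\qquad \mb U=\Mat{\mb I\\ \mb 0},
  \qquad \mb P\mb C=\Mat{\mb 0&\mb 0\\ \mb 0&\mb X-\mb Y\mb Z}.
\end{equation}
In particular, $\det\mb C=\det(\mb X-\mb Y\mb Z)$. The second is the deflation
of the first $i-1$ coordinates from a matrix $\mb S$ close to $\mb I$. The
$(i,i)$ entry of the deflated matrix is the {\it pivot} $\sigma_i(\mb S)$, and
\begin{equation}\label{LDR}
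  \mb S=\mb L\,{\rm diag}(\sigma_i(\mb S))\,\mb R,
\end{equation}
where $\mb L$ and $\mb R$ are unit lower and upper triangular and depend
holomorphically on $\mb S$.

From now on $\mb X,\mb Y,\mb Z$ are block diagonal. Each has $J$ blocks, of
sizes $k\times k$, $k\times\ell$ and $\ell\times k$, respectively, and we
write $K=Jk$. The trilinear form ${\rm tr}(\mb X\mb Y\mb Z)$ represents $J$
independent matrix products. The {\it rank} of a trilinear form is the least
number of products of three linear forms that add up to it. Its {\it border
rank} is the least $r$ such that it is a limit of complex forms of rank at
most $r$. We denote the border rank of ${\rm tr}(\mb X\mb Y\mb Z)$ by
$\mu(J,k,\ell)$.

Let $\omega(a)$ be the exponent of multiplying an $N\times N^a$ matrix by an
$N^a\times N$ matrix. These exponents are the same over $\RR$ and $\CC$. We
use the known inequalities
\begin{equation}\label{mu}
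  \mu(J,k,k)\ge Jk^\omega,\qquad
  \mu(1,k,\ell)\ge k^{\omega(a)}\quad\text{if }\ell\ge k^a .
\end{equation}
The first is Sch\"onhage's asymptotic sum inequality~\cite{Sch81}. The second
is the rectangular form of Bini's theorem; see~\cite{LotR83}
and~\cite[Chapter~15]{BurCS97}.

\begin{lemma}\label{lem:pivots}
Let $\lambda_1,\dots,\lambda_K$ be nonzero numbers, and let
\[
  G(\mb X,\mb Y,\mb Z)=\sum_{i=1}^K\lambda_i
  \log\sigma_i(\mb I+\mb X-\mb Y\mb Z).
\]
Then the third derivative of $G$ at the origin has border rank at least
$\mu(J,k,\ell)$.
\end{lemma}

\begin{proof}
We have
$\sigma_i(\mb I+\mb E)=1+E_{ii}-\sum_{j<i}E_{ij}E_{ji}+O(\|\mb E\|^3)$. Hence
\[
  \sum_i\lambda_i\log\sigma_i(\mb I+\mb E)
  =\sum_i\lambda_iE_{ii}-\frac12\sum_{i,j}\lambda_{\max(i,j)}E_{ij}E_{ji}
  +O(\|\mb E\|^3).
\]
The third derivative of $G$ in the directions $(\mb X,\mb 0,\mb 0)$,
$(\mb 0,\mb Y,\mb 0)$, $(\mb 0,\mb 0,\mb Z)$ is the coefficient of $abc$ for
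$\mb E=a\mb X-bc\,\mb Y\mb Z$. This coefficient is
$\sum_{i,j}\lambda_{\max(i,j)}X_{ji}(\mb Y\mb Z)_{ij}$, and it becomes
${\rm tr}(\mb X\mb Y\mb Z)$ when the entries of $\mb X$ are rescaled.
\end{proof}

We next describe the methods to which our bounds apply. Let
$\mb z=(z_1,\dots,z_n)$ be the input. A {\it program} of length $T$ is a
sequence $g_1,\dots,g_T$ of germs of holomorphic functions at some point of
$\CC^n$ with the following property. Write
$\mathcal S_j={\rm span}_\CC\{1,z_1,\dots,z_n,g_1,\dots,g_j\}$. For each $j$
there are $u_j,v_j\in\mathcal S_{j-1}$ such that
\begin{enumerate}
\item[(1)] $g_j$ is algebraic over the field $\CC(u_j,v_j)$, or
\item[(2)] $g_j=\exp u_j$ or $\exp g_j=u_j$.
\end{enumerate}
The program {\it computes} a vector $\mb f$ of rational functions if all
components of $\mb f$ lie in $\mathcal S_T$. Thus linear combinations are
free, and case (1) admits every algebraic function of two arguments at unit
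cost.

A {\it real algorithm} is a finite or countable computation tree with real
constants, sign tests, the four arithmetic operations, roots, $\exp$ and
$\log$. Its {\it cost} on an input is the number of operations performed, not
counting tests, additions, subtractions and multiplications by constants.

\begin{lemma}\label{lem:real}
If a real algorithm returns $\mb f(\mb z)$ at cost at most $T$ on a set of
inputs of positive Lebesgue measure, then a program of length at most $T$
computes $\mb f$.
\end{lemma}

\begin{proof}
A subset $\mathcal E$ of positive measure follows one finite path. We go along
this path and maintain a ball that meets $\mathcal E$ in positive measure and
on which all values so far are analytic. A divisor, or the argument of a root
or logarithm, vanishes either identically or on a null set. The first case can
occur only for a root, which is then zero. In the second case we pass to a
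smaller ball without zeros. At the end the output agrees with $\mb f$ on a set
of positive measure, and hence identically.
\end{proof}

By Fubini's theorem the lemma extends to randomized algorithms that succeed
with positive probability, since the random numbers can be fixed.

To make breakdowns visible we use a normal form. A program is {\it normal} if
each step produces two algebraic functions $g_j$ and $h_j\ne0$ of $\mb z$ in
one of the following ways:
\begin{enumerate}
\item[(a)] $\Phi_j(u_j,v_j,g_j)=0$ and $h_j=H_j(u_j,v_j)$, where
  $u_j,v_j\in\mathcal S_{j-1}$. Here $\Phi_j(u,v,y)$ is a polynomial of
  positive degree in $y$, and the polynomial $H_j(u,v)$ is divisible by the
  leading coefficient and by the discriminant of $\Phi_j$ with respect to $y$.
\item[(b)] $g_j=h_j=c\prod_{i<j}h_i^{r_i}$, where $c\ne0$ and $r_i\in\QQ$.
\end{enumerate}
We call $h_j$ the {\it breakdown function} of step $j$. For a product one can
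take $h_j=1$, for a quotient the divisor, and for a square root the radicand.

The following reduction is an instance of Risch's structure
theorem~\cite{Ris79}. We derive it from the theorem of Ax~\cite{Ax71}: if the
germs $x_1,\dots,x_r$ are linearly independent over $\QQ$ modulo constants,
then $\CC(x_1,\dots,x_r,e^{x_1},\dots,e^{x_r})$ has transcendence degree at
least $r+{\rm rank}(\partial x_i/\partial z_j)$ over $\CC$.

\begin{lemma}\label{lem:normal}
If a program of length $T$ computes $\mb f$, then so does a normal program of
length at most $T$, possibly with additional input variables on which $\mb f$
does not depend.
\end{lemma}

\begin{proof}
A step of type (1) has the form (a), with $\Phi_j$ obtained by clearing
denominators in the minimal polynomial of $g_j$ over $\CC(u_j,v_j)$.

A step of type (2) involves a pair $(x,y)$ with $y=e^x$. Call it independent
if $x$ is not a constant plus a rational linear combination of the $x$'s of
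earlier pairs. Let $(x_i,y_i)$, $i\le r$, be the independent pairs, and let
$\theta_i\in\{x_i,y_i\}$ be the value produced by the corresponding step.
Every other pair satisfies
\[
  x=c+\sum r_ix_i,\qquad y=e^c\prod y_i^{r_i},\qquad r_i\in\QQ,
\]
where $i$ runs over earlier independent pairs. So all $g_j$ are algebraic over
$\CC(\mb z,\theta_1,\dots,\theta_r)$.

Apply Ax's theorem to $x_1,\dots,x_r,\gamma z_1,\dots,\gamma z_n$, which are
independent modulo constants for all but countably many $\gamma\in\CC$. After
discarding the $n$ functions $e^{\gamma z_i}$ we find that
$\CC(\mb z,g_1,\dots,g_T)$ has transcendence degree at least $n+r$. Hence
$\mb z,\theta_1,\dots,\theta_r$ are algebraically independent. We may
therefore regard the $\theta_i$ as new input variables and the $g_j$ as
algebraic functions of all inputs. This preserves every polynomial relation.

Now replace the $i$-th independent step by a step (a) with
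$u_j=g_j=h_j=y_i$. The remaining logarithms are linear combinations of
available values and can be dropped. The remaining exponentials have the
form (b).
\end{proof}

The last lemma of this section is a variant of the Taylor expansion arguments
in~\cite{Str73,BauS83}.

\begin{lemma}\label{lem:third}
Consider a branch of a normal program of length $T$ at a point where all $g_j$
are holomorphic and no $h_j$ vanishes. For any constants $c_j$, the third
derivative of $F=\sum_jc_j\log h_j$ at this point has rank at most $12T$.
\end{lemma}

\begin{proof}
Let $\mathcal S_j'$ be spanned by $\mathcal S_j$ and
$\log h_1,\dots,\log h_j$. Locally, both $g_j$ and $\log h_j$ are holomorphic
functions of two elements $u_j,v_j\in\mathcal S_{j-1}'$. In case (a) this
follows from the implicit function theorem. In case (b) take
$u_j=\sum_{i<j}r_i\log h_i$ and $v_j=0$.

Let $\mathcal B$ be the list of the $4T$ bilinear forms $a\otimes b$ with
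$a,b\in\{Du_j,Dv_j\}$ for the same $j$. By the chain rule and induction on
$j$, every $g\in\mathcal S_j'$ satisfies $D^2g\in{\rm span}\,\mathcal B$ and
\[
  D^3g(\xi_1,\xi_2,\xi_3)=\sum_{\beta\in\mathcal B}
  \big(l_\beta(\xi_1)\beta(\xi_2,\xi_3)+l'_\beta(\xi_2)\beta(\xi_1,\xi_3)
  +l''_\beta(\xi_3)\beta(\xi_1,\xi_2)\big)
\]
with suitable linear forms $l_\beta,l'_\beta,l''_\beta$. Indeed, each new term
in step $j$ is a linear form times $D^2u_j$, $D^2v_j$ or a member of
$\mathcal B$. The sum consists of at most $12T$ products.
\end{proof}

\section{A general lower bound theorem}
\label{sec:main}

In this section we show that the function $G$ of Lemma~\ref{lem:pivots} is a
limit of affine restrictions of the function $F$ of Lemma~\ref{lem:third}. The
outcome is Theorem~\ref{thm:main}. We assume that $\mb f$ is a vector of
rational functions of $\mb z\in\CC^n$, and that there are a polynomial
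$p(\mb z)$ and a complex affine map
$\varphi:(\mb X,\mb Y,\mb Z)\mapsto\mb z$ such that
\begin{enumerate}
\item[(H1)] $\mb f$ has no holomorphic extension to a neighborhood of any zero
  of $p$;
\item[(H2)] $p\circ\varphi$ is not the zero polynomial, and it vanishes
  whenever $\mb X-\mb Y\mb Z$ is singular.
\end{enumerate}
Additional input variables affect neither condition. By
Lemma~\ref{lem:normal} we may thus consider a normal program of length $T$
that computes $\mb f$.

Let $m=K+1$ and $\mb d=(d_1,\dots,d_m)$. We parametrize the inputs by
\begin{equation}\label{param}
  \mb z(\pi,\mb d)=\varphi\big(\mb Y\mb Z+
  \mb V\,{\rm diag}(d_1,\dots,d_K)\,\mb W,\ \mb Y,\ \mb Z\big)+d_m\zeta ,
\end{equation}
where $\pi=(\mb V,\mb W,\mb Y,\mb Z,\zeta)$, the matrices $\mb V,\mb W$ have
the same block structure as $\mb X$, and $\zeta\in\CC^n$. The last term makes
the parametrization surjective. It is needed because the program may break
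down on the whole image of $\varphi$. For positive integers $M$ and $q$ we put
\begin{equation}\label{scales}
  d_1=\tau_1^q,\qquad d_i=\tau_i^q\,d_{i-1}^M\quad(i=2,\dots,m).
\end{equation}
For small $\tau=(\tau_1,\dots,\tau_m)$ we then have
$|d_1|\gg\dots\gg|d_m|$.

The program can be continued analytically to such inputs, however far they are
from those it was designed for. The relations (a) and (b), and the identity of
the output with $\mb f$, persist under continuation. The next lemma follows
Jung's classical treatment of algebraic functions that branch only along
coordinate hyperplanes.

\begin{lemma}\label{lem:monomial}
There are $M$, $q$, a ball $\mathcal P$ with center $\pi_0$, and
$0<\rho<1$ with the following property. A branch of the program, composed
with~\eqref{param} and~\eqref{scales}, is single-valued and holomorphic for
$\pi\in\mathcal P$, $0<|\tau_i|<\rho$, and there
\begin{equation}\label{monomial}
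  h_j=d_1^{\alpha_{j1}}\cdots d_m^{\alpha_{jm}}\,e_j(\pi,\tau),
  \qquad\alpha_{ji}\in\QQ .
\end{equation}
Each $e_j$ is holomorphic for $\pi\in\mathcal P$, $|\tau_i|<\rho$, with values
in an open half-plane that does not contain $0$.
\end{lemma}

\begin{proof}
Take the minimal polynomials over $\CC(\mb z)$ of all nonzero $g_j$ and $h_j$,
and clear their denominators. Let $\Delta(\mb z)\ne0$ be the product of their
leading coefficients, constant coefficients and discriminants. In the
connected set $\{\Delta\ne0\}$ the program can be continued along every path.
It has finitely many branches there, and no $h_j$ vanishes.

Write $\Delta(\mb z(\pi,\mb d))=\sum_\gamma c_\gamma(\pi)\mb d^\gamma$, which
is a nonzero polynomial. Let $M\ge2$ exceed all exponents $\gamma_i$ that
occur, and put $t_i=\tau_i^q$. The exponent of $t_i$ in $\mb d^\gamma$ is the
number with the base-$M$ digits $\gamma_m,\dots,\gamma_i$. Among the
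$\gamma$ with $c_\gamma\ne0$, the one that minimizes this number for $i=1$
minimizes it for all $i$. Its monomial in $t$ therefore properly divides all
the others. Choose $\pi_0$ with $c_\gamma(\pi_0)\ne0$ for this $\gamma$. On a
ball around $\pi_0$ times a polydisc around $t=0$, the function $\Delta$ is
then a monomial in $t$ times a {\it unit}, that is, a holomorphic function
without zeros.

The part of this domain where all $t_i\ne0$ has fundamental group
$\mathbb Z^m$, which permutes the finitely many branches. For a suitable $q$
they all become single-valued in $\tau$, and we fix one of them.

Let $a$ and $a'$ be the leading and the constant coefficient of the polynomial
of $h_j$. They divide $\Delta$, so each is a monomial times a unit. The
functions $ah_j$ and $a'/h_j$ are roots of monic polynomials with holomorphic
coefficients. They are thus locally bounded, and they extend holomorphically
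across the hyperplanes $\tau_i=0$. Their product is $aa'$, so each of them is
again a monomial times a unit. Hence $h_j$ is a Laurent monomial in $\tau$
times a unit. By~\eqref{scales} this monomial is a product of rational powers
of the $d_i$. The half-plane condition is obtained by shrinking the domain.
\end{proof}

A single breakdown function may involve only one of the $d_i$. The central
observation is that together they involve all of $d_1,\dots,d_K$.

\begin{lemma}\label{lem:winding}
For every $i\le K$ there is a $j$ with $\alpha_{ji}\ne0$.
\end{lemma}

\begin{proof}
Suppose that $\alpha_{ji}=0$ for all $j$. By (H2) we can choose $(\pi,\mb d)$
in the domain of Lemma~\ref{lem:monomial} such that $p$ does not vanish at the
first term of~\eqref{param}. Replace $d_i$ by $sd_i$ with a complex variable
$s$. The value of $p$ at this term becomes a nonzero polynomial in $s$, and by
(H2) it vanishes at $s=0$. We may decrease $|d_m|$ without leaving the domain.
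By Hurwitz's theorem we can thus assume that $p(\mb z)=0$ for some $s=s_*$
with $|s_*|<1$.

Now let $s$ range over a disc $|s|<1+\eta$ and $\zeta$ over a small ball
around its chosen value, with all other parameters fixed. Call this convex set
$\mathcal W$. The domain of Lemma~\ref{lem:monomial} restricts only the moduli
of the entries of $\mb d$. For small $\eta$, formula~\eqref{monomial}
therefore applies along every circle $|s|=r$ with $1\le r<1+\eta$.

We claim that the germs of $g_j$ and $h_j$ at $s=1$ extend holomorphically to
$\mathcal W$, and that $h_j$ has no zeros there. Assume this for all steps
before step $j$. In case (b) the claim follows at once, since $\mathcal W$ is
simply connected. In case (a) the functions $u_j$, $v_j$ and $h_j$ are
holomorphic on $\mathcal W$. Because $\alpha_{ji}=0$, the argument of $h_j$
changes by less than $\pi$ along each of the circles above. Its winding number
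is therefore zero, and by the argument principle $h_j$ has no zeros in
$\mathcal W$. The equation $\Phi_j(u_j,v_j,y)=0$ then defines an unbranched
covering of $\mathcal W$, so its root $g_j$ extends. This proves the claim.

It follows that the output is holomorphic on $\mathcal W$. For each component
$a/b$ of $\mb f$, the identity $b\cdot\text{output}=a$ holds throughout
$\mathcal W$. For $s=s_*$ the map $\zeta\mapsto\mb z$ is an affine
isomorphism. So $\mb f$ has a holomorphic extension near a zero of $p$, in
contradiction to (H1).
\end{proof}

By Lemma~\ref{lem:winding} we can choose constants $c_j$ such that
$\lambda_i=\sum_jc_j\alpha_{ji}\ne0$ for all $i\le K$. Up to an additive
constant,
\begin{equation}\label{F}
  F=\sum_jc_j\log h_j=\sum_{i=1}^m\lambda_i\log d_i+e(\pi,\tau),
\end{equation}
where $e=\sum_jc_j\log e_j$ is holomorphic at $(\pi_0,0)$.

It remains to turn the $d_i$ into pivots by a substitution that is
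{\it affine} in the input. Write
$\pi_0=(\mb V_0,\mb W_0,\mb Y_0,\mb Z_0,\zeta_0)$. For small $\epsilon>0$ let
$\mb d$ be given by~\eqref{scales} with all $\tau_i=\epsilon$, and let
$\mb D={\rm diag}(\sqrt{d_1},\dots,\sqrt{d_K})$. Define
\begin{align*}
  \mb Y_\epsilon&=\mb Y_0+\mb V_0\mb D\mb Y,\qquad
  \mb Z_\epsilon=\mb Z_0+\mb Z\mb D\mb W_0,\\
  \mb X_\epsilon&=\mb Y_0\mb Z_0+\mb V_0\mb D\mb Y\mb Z_0
     +\mb Y_0\mb Z\mb D\mb W_0+\mb V_0\mb D(\mb I+\mb X)\mb D\mb W_0 .
\end{align*}
Then $\psi_\epsilon(\mb X,\mb Y,\mb Z)=
\varphi(\mb X_\epsilon,\mb Y_\epsilon,\mb Z_\epsilon)+d_m\zeta_0$ is an affine
map. Put $\mb S=\mb I+\mb X-\mb Y\mb Z$ and $\sigma_i=\sigma_i(\mb S)$.
By~\eqref{LDR} the deflated block is
\begin{align*}
  \mb X_\epsilon-\mb Y_\epsilon\mb Z_\epsilon
  &=\mb V_0\mb D\mb S\mb D\mb W_0
  =\mb V_\epsilon\,{\rm diag}(d_i\sigma_i)\,\mb W_\epsilon,\\
  \mb V_\epsilon&=\mb V_0\,\mb D\mb L\mb D^{-1},\qquad
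  \mb W_\epsilon=\mb D^{-1}\mb R\mb D\,\mb W_0 .
\end{align*}
Thus $\psi_\epsilon(\mb X,\mb Y,\mb Z)$ is the input~\eqref{param} with the
parameters
\[
  \pi'=(\mb V_\epsilon,\mb W_\epsilon,\mb Y_\epsilon,\mb Z_\epsilon,\zeta_0),
  \qquad d_i'=d_i\sigma_i,\qquad
  \tau_i'=\epsilon\,(\sigma_i/\sigma_{i-1}^M)^{1/q},
\]
where $\sigma_0=\sigma_m=1$ and principal roots are taken.

As $\epsilon\to0$ we have $\mb D\to\mb 0$ and $d_i/d_j\to0$ for $i>j$. Hence
$\mb D\mb L\mb D^{-1}$ and $\mb D^{-1}\mb R\mb D$ tend to $\mb I$. Therefore
$(\pi',\tau')\to(\pi_0,0)$, uniformly for $(\mb X,\mb Y,\mb Z)$ in a fixed
complex neighborhood of the origin. By~\eqref{F},
\[
  F(\psi_\epsilon(\mb X,\mb Y,\mb Z))-F(\psi_\epsilon(\mb 0,\mb 0,\mb 0))
  \ \longrightarrow\ \sum_{i=1}^K\lambda_i\log\sigma_i(\mb S)
  =G(\mb X,\mb Y,\mb Z)
\]
uniformly on this neighborhood. The functions are holomorphic, so their third
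derivatives at the origin converge as well. On the left these have rank at
most $12T$, by Lemma~\ref{lem:third} and because $\psi_\epsilon$ is affine. On
the right Lemma~\ref{lem:pivots} applies. We have proved the following result.

\begin{theorem}\label{thm:main}
Suppose that $\mb f$ satisfies {\rm(H1)} and {\rm(H2)}. Then every program
that computes $\mb f$ has length
\[
  T\ge\mu(J,k,\ell)/12 .
\]
The same bound holds for the cost of every real algorithm that returns
$\mb f(\mb z)$ on a set of inputs of positive measure.
\end{theorem}

Note that $\varphi$ may be complex. Its image need not contain any input for
which the algorithm works, or even any real input.

\section{Dense matrices and Gaussian elimination}
\label{sec:dense}

Let $\mb A$ range over a linear space of $N\times N$ matrices that contains a
nonsingular matrix. Let $\mb z$ consist of the coordinates of $\mb A$ and
$\mb b$, and put
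\[
  \mb f=\mb A^{-1}\mb b,\qquad p=\det\mb A .
\]
Then (H1) always holds. Indeed, if $\mb f$ is holomorphic near
$(\mb A_*,\mb b_*)$, then $\mb A_*\mb f(\mb A_*,\mb b)=\mb b$ for all $\mb b$
near $\mb b_*$, so $\mb A_*$ is nonsingular. Only (H2) has to be checked.

\begin{theorem}\label{thm:dense}
Suppose that a real algorithm solves~\eqref{Axb} at cost at most $T$ on a set
of pairs $(\mb A,\mb b)$ of positive measure. Then
\[
  T\ge\lfloor N/2\rfloor^\omega/12 .
\]
If the measure is taken in the space of symmetric matrices, then
$T\ge\lfloor N/4\rfloor^\omega/12$. In particular, the exponent of solving one
linear system is $\omega$, both for general and for symmetric positive
definite matrices.
\end{theorem}

\begin{proof}
Take $J=1$ and $\ell=k$. In the general case let $k=\lfloor N/2\rfloor$, and
let $\varphi$ give the matrix $\mb C$ of~\eqref{C}. In the symmetric case let
$k=\lfloor N/4\rfloor$, and let $\varphi$ give
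\begin{equation}\label{sym}
  \Mat{\mb 0&\mb C\\ \mb C^\T&\mb 0}.
\end{equation}
In both cases we pad with an identity block and set $\mb b=\mb 0$. The
determinants are $\det(\mb X-\mb Y\mb Z)$ and
$\pm\det(\mb X-\mb Y\mb Z)^2$, so (H2) holds. The bounds follow from
Theorem~\ref{thm:main} and~\eqref{mu}. The matching upper bound is that
of~\cite{Str69,BunH74}.
\end{proof}

The first bound also holds for the single number $(\mb A^{-1})_{11}$. The
determinant is irreducible and does not divide the cofactor, so this function
is unbounded near every singular matrix.

\begin{example}\rm
Apply Gaussian elimination without pivoting to $\mb C$. Its last $k$ divisors
are the pivots of $\mb V\,{\rm diag}(d_i)\,\mb W$, up to the perturbation
$d_m\zeta$. For generic $\mb V$ and $\mb W$, the Cauchy--Binet formula shows
that the $i$-th of them behaves like a constant times $d_i$. So elimination
satisfies Lemma~\ref{lem:winding} with $k$ different breakdown functions.
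Cramer's rule satisfies it with the one divisor $\det\mb C$, which behaves
like $d_1\cdots d_k$.
\end{example}

Since any set of positive measure is allowed, neither random inputs nor good
conditioning make the exact problem easier.

\begin{corollary}\label{cor:random}
Let $(\mb A,\mb b)$ have a probability density on
$\RR^{N\times N}\times\RR^N$. For every real algorithm, deterministic or
randomized, the probability of returning $\mb A^{-1}\mb b$ at cost less than
$\lfloor N/2\rfloor^\omega/12$ is zero.
\end{corollary}

This covers Gaussian matrices and arbitrarily small random perturbations of
$\mb I$. It answers the question on random systems in~\cite{Ams26} for exact
solutions and continuous distributions, but not for approximate solutions.

Exactness can be dropped if the algorithm has to handle all nonsingular
matrices within a fixed budget. The following result gives hardness of the
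kind studied in~\cite{BafV21} without a conjecture on the rank.

\begin{theorem}\label{thm:approx}
Let $0\le\theta<1$, where $\theta$ may depend on $N$. Suppose that a finite
computation tree with the operations $+,-,\times,/$ and sign tests returns, for
every nonsingular $\mb A$ and every $\mb b$, a vector $\mb x$ with
$\|\mb b-\mb A\mb x\|_2\le\theta\|\mb b\|_2$. If all paths have cost at most
$T$, then $T+1\ge\lfloor N/2\rfloor^\omega/12$.
\end{theorem}

\begin{proof}
Consider the finitely many nonzero rational functions of $(\mb A,\mb b)$ that
are computed at the nodes, written in lowest terms. Suppose that $\det\mb A$
divides the denominator or the numerator of one of them. Then this function or
its reciprocal satisfies (H1), and we conclude as in Theorem~\ref{thm:dense}.

Otherwise consider the real pairs with ${\rm rank}\,\mb A=N-1$ and
${\rm dist}(\mb b,{\rm im}\,\mb A)>\theta\|\mb b\|_2$. They form a nonempty
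open subset of the smooth real part of the irreducible hypersurface
$\det\mb A=0$, so they are Zariski dense in it. Hence at one such pair
$(\mb A_*,\mb b_*)$ none of the numerators and denominators vanishes. All
nonsingular inputs near this pair follow the same path, and the output has a
limit $\mb x_*$. Then
$\|\mb b_*-\mb A_*\mb x_*\|_2\le\theta\|\mb b_*\|_2$, a contradiction.
\end{proof}

\section{Rectangular matrices and the normal equations}
\label{sec:rect}

Now let $\mb A\in\RR^{N'\times N}$ with $N'\ge N+2$ and $N\ge2$. The least
squares solution is $\mb f=(\mb A^\T\mb A)^{-1}\mb A^\T\mb b$. For $N'\gg N$
the dominant cost of the normal equations is the formation of $\mb A^\T\mb A$.
Randomized preconditioning avoids this product when an approximation
suffices~\cite{RokT08}. We show that an exact method cannot avoid its cost.

\begin{theorem}\label{thm:ls}
A real algorithm that returns the least squares solution at cost at most $T$
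on a set of positive measure satisfies
\[
  T\ge\tfrac1{12}\,\mu\big(1,\lfloor N/2\rfloor,\lfloor(N'-N)/2\rfloor\big).
\]
For $N'=\lceil N^a\rceil$ with a fixed $a>1$, the exponent of the least
squares problem is $\omega(a)$.
\end{theorem}

\begin{proof}
Let $p=\det(\mb A^\T\mb A)$, where the transpose involves no conjugation. If
$\mb f$ is holomorphic near a point, then so is its derivative
$\mb H=(\mb A^\T\mb A)^{-1}\mb A^\T$ with respect to $\mb b$, and so is
$\mb H\mb H^\T=(\mb A^\T\mb A)^{-1}$. This proves (H1).

Let $k=\lfloor N/2\rfloor$ and $\ell=\lfloor(N'-N)/2\rfloor$, and put
\[
  \mb B_1=\Mat{\mb Z\\ \mb X},\qquad \mb B_2=\Mat{-\mb Y^\T\\ \mb I},\qquad
  \mb A=\frac1{\sqrt2}\Mat{\mb B_1&\mb B_2\\ {\rm i}\mb B_1&-{\rm i}\mb B_2}.
\]
Then
\[
  \mb A^\T\mb A=\Mat{\mb 0&(\mb X-\mb Y\mb Z)^\T\\ \mb X-\mb Y\mb Z&\mb 0}.
\]
Padding $\mb A$ with a diagonal entry $1$ and a zero row, where necessary,
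gives an affine map that satisfies (H2). The bound follows from
Theorem~\ref{thm:main}.

For $N'=\lceil N^a\rceil$ and large $N$ we have $\ell\ge k^a$, so
$T\ge k^{\omega(a)}/12$ by~\eqref{mu}. The normal equations can be formed and
solved with $O(N^{\omega(a)+\epsilon})$ operations.
\end{proof}

\section{Sparse matrices and variants of Cholesky factorization}
\label{sec:sparse}

In this section $\mb A$ is symmetric with a prescribed sparsity pattern, and
measure refers to the space of such matrices and of all right-hand sides. The
bounds therefore apply to methods that handle only the positive definite
matrices with this pattern, or only the strictly diagonally dominant
M-matrices. We write $c$ for positive absolute constants.

\subsection{Band matrices}

Let $A_{ij}=0$ for $|i-j|\ge w$, where $4\le w\le N$. For positive definite
$\mb A$, block elimination with blocks of order $w$ solves~\eqref{Axb} with
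$O(Nw^{\omega-1+\epsilon})$ operations.

\begin{theorem}
A real algorithm that solves such systems at cost at most $T$ on a set of
positive measure satisfies $T\ge cNw^{\omega-1}$.
\end{theorem}

\begin{proof}
Let $\ell=k=\lfloor w/4\rfloor$ and $J=\lfloor N/(4k)\rfloor$. Place $J$
independent matrices of the form~\eqref{sym} along the diagonal, and pad with
an identity block. Then (H2) holds, and Theorem~\ref{thm:main}
and~\eqref{mu} give $T\ge Jk^\omega/12$.
\end{proof}

\subsection{Five-point matrices and nested dissection}

Let $N=\nu^2$, and let the off-diagonal pattern of $\mb A$ be the
$\nu\times\nu$ grid. For positive definite $\mb A$, nested dissection with fast
matrix multiplication needs $O(N^{\omega/2+\epsilon})$
operations~\cite{LipRT79}. The following theorem extends the optimality of its
exponent from elimination orders~\cite{HofMR73} to all real algorithms.

\begin{theorem}
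For sufficiently large $N$, a real algorithm that solves five-point systems at
cost at most $T$ on a set of positive measure satisfies
$T\ge cN^{\omega/2}$.
\end{theorem}

\begin{proof}
Let $\mb C$ be the matrix~\eqref{C} with $J=1$ and $\ell=k$. It suffices to
construct a symmetric matrix on a grid of side $O(k)$ that depends affinely on
$\mb C$ and has determinant $\pm(\det\mb C)^2$.

We first draw a weighted directed graph as a crossbar. It has $2k$ vertical
and $2k$ horizontal directed paths with arcs of weight $1$. Near their
crossing, an arc of weight $(\mb I-\mb C)_{ij}$ leads from the $j$-th vertical
path to the $i$-th horizontal path. The end of the $i$-th horizontal path is
led back, on its own track and with weight $1$, to the first node of the
$i$-th vertical path. Let $\mb G$ contain the weight of the arc $u\to v$ in
position $(v,u)$. Without the $2k$ first nodes the graph is acyclic. The block
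of $\mb I-\mb G$ on all other nodes thus has determinant $1$, and deflating
these nodes leaves $\mb I-(\mb I-\mb C)$. Hence
$\det(\mb I-\mb G)=\det\mb C$.

Next we remove the crossings by the usual crossover for linear circuits. After
subdividing arcs, each crossing involves two arcs $a\to a'$ and $b\to b'$ of
weight $1$ with their own end nodes. Replace them by a new node $s$ and arcs
that express
\[
  s=a+b,\qquad a'=s-b,\qquad b'=s-a .
\]
This can be drawn without crossings. Deflating $s$, whose pivot is $1$,
restores the two arcs, so the determinant is unchanged. We keep the name
$\mb G$ for the new matrix.

At every node there are now at most two incoming and two outgoing arcs, and
the incoming ones are consecutive in the drawing. The graph of
\[
  \Mat{\mb 0&\mb I-\mb G\\ (\mb I-\mb G)^\T&\mb 0}
\]
arises by splitting each node into two adjacent vertices, one for the incoming
and one for the outgoing arcs. It is therefore planar and bipartite with
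degrees at most three. Its drawing consists of $O(k)\times O(k)$ cells, each
showing one of finitely many patterns. After refining the cells by a constant
factor, we can place the two vertex classes on the two checkerboard colors of
a grid and route the edges along internally disjoint grid paths.

These paths have odd length. On the path for an edge of weight $a$ we use the
weights $a,-1,1,\dots,-1,1$ and zero diagonal entries. Deflating the two ends
of an edge of weight $-1$ shortens the path by two and changes only the sign
of the determinant. Finally, unused grid points get the diagonal entry $1$,
and unused grid edges get the weight $0$. The resulting matrix has the
required determinant, so (H2) holds with $k\ge c\nu$.
\end{proof}

Diagonally dominant systems can be solved {\it approximately} in nearly linear
time per digit; see Jambulapati and Sidford~\cite{JamS21}. Unless $\omega=2$,
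their exact solution is therefore polynomially more expensive, already on a
square grid.

\section{Conclusions}

We have shown that solving a single linear system has the same exponent as
matrix multiplication. An exact method must break down on the way to a
singular matrix, and a winding number argument shows that it must do so at
every stage of a nested deflation. Its breakdown functions then determine the
pivots of the deflated matrix, and with them a matrix product. The same
argument shows that the normal equations, block elimination for band matrices
and nested dissection on square grids have optimal exponents when they use
fast multiplication.

Our proof needs an exact identity or a cost bound that is uniform in the
input, since it continues the method to extremely ill-conditioned matrices. It
does not decide whether accuracy $\epsilon$ can be reached with
$N^\beta\,{\rm polylog}(\kappa(\mb A)/\epsilon)$ operations for some
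$\beta<\omega$, and it says nothing about bit complexity. The optimality of
nested dissection on three-dimensional grids is not settled here either. Such
a grid has too few entries to hold a dense matrix whose order is the size of
its separators.

\end{document}
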